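\documentclass[10pt]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\A}{\mathbb A}
\newcommand{\T}{\mathbb T}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\Qb}{\overline{\Q}}
\newcommand{\cM}{\mathcal M}
\newcommand{\cA}{\mathcal A}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cC}{\mathcal C}
\newcommand{\cL}{\mathcal L}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\cR}{\mathcal R}
\newcommand{\CH}{\mathrm{CH}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\OO}{\mathrm{O}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\GSpin}{\mathrm{GSpin}}
\newcommand{\RZ}{\mathrm{RZ}}
\newcommand{\Frob}{\mathrm{Frob}}
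\newcommand{\tr}{\operatorname{tr}}
\newcommand{\sgn}{\mathrm{sgn}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\cl}{\mathrm{cl}}

\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{BigThm}{Theorem}
\renewcommand{\theBigThm}{\Alph{BigThm}}
\numberwithin{equation}{section}

\title{Supersingular Cycles Are Boundaries}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\cM$ be the smooth integral model of a Shimura variety of type $\GSpin(2m,2)$, and let $p$ be a good prime that is inert in the discriminant field. The supersingular locus modulo $p$ has dimension $m$, and each of its irreducible components carries a positive definite lattice. We prove that the Hecke operator $T(p)$ sends Kudla's generating series of codimension $m+1$ special cycles to the sum of these components, weighted by the theta series of their lattices. We deduce that this sum vanishes in the Chow group of $\cM$. This produces, in every even dimension, higher Chow cycles over $\Q$ with boundary on the supersingular locus, as Beilinson's conjectures predict. As an application we prove the Bloch--Kato conjecture on the order of vanishing at $s=1$ for standard $L$-functions of definite even orthogonal groups of any rank, for forms of trivial weight, under a large image hypothesis and a local hypothesis at finitely many primes.
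\end{abstract}

\section{Introduction}

Let $(V,Q)$ be a quadratic space over $\Q$ of signature $(2m,2)$ with $m\ge 1$, and put $r=m+1$, so that $\dim V=2r$. Let $\chi$ be the quadratic character attached to $(-1)^r\det V$, which we assume to be nontrivial. Fix an even integer $N$ and a lattice $L\subset V$ with $Q(L)\subset \Z$ that is self-dual at all primes $q\nmid N$. Let $G=\GSpin(V)$, and let $K=K_N\prod_{q\nmid N}G(\Z_q)$ be a neat compact open subgroup of $G(\A_f)$ contained in the unit group of the Clifford algebra of $L\otimes\widehat\Z$. The associated Shimura variety $M$ has a smooth quasi-projective model
$$
\cM\longrightarrow \mathrm{Spec}\,\Z[1/N]
$$
of relative dimension $2m$. Chow groups are taken with rational coefficients. The letter $p$ always denotes a prime with $p\nmid N$ and $\chi(p)=-1$.

In their refinement of the work of Gross and Zagier on singular moduli \cite{GZ}, Howard and Yang \cite{HY} study special cycles that have empty generic fiber and consist of supersingular points in a single characteristic. They identify the degrees of these cycles with Fourier coefficients of a modular form of weight one, as Kudla's program \cite{Ku} suggests. The counterparts of such cycles on $\cM$ are the irreducible components $Y$ of the supersingular locus of $\cM_{\F_p}$. These have dimension $m$, and so the question of their degrees gives way to that of their classes
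$$
[Y]\in \CH^r(\cM).
$$

For a smooth proper model, Beilinson's conjectures \cite{Be} predict that every cycle supported in a closed fiber is torsion. In other words, a multiple of it should be the boundary of a higher Chow cycle on the generic fiber that has no boundary at any other good prime. In relative dimension zero this follows from the finiteness of the class number. For cycles whose cohomology classes do not come from the generic fiber, few other cases are known. The basic one is due to Mildenhall \cite{Mi} and Flach \cite{Fl}, who treat the graph of Frobenius on the square of a modular curve by means of modular units. Langer \cite{La} and Wang \cite{Wa} have related constructions on Hilbert modular surfaces and their quaternionic forms. The components $Y$ are a natural test in higher dimension, since by the work of Xiao and Zhu \cite{XZ} they are the source of the new Tate classes that appear modulo $p$. The purpose of this paper is to show that they are boundaries, in the sense made precise below.

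Let $\cA\to\cM$ be the Kuga--Satake abelian scheme. For $S\to \cM$ and $\mu=(\mu_i)\in (L^\vee/L)^r$, write $V_\mu(\cA_S)=\prod_i V_{\mu_i}(\cA_S)$ for the set of $r$-tuples of special quasi-endomorphisms with denominator $\mu$. Such a tuple $x$ has a moment matrix $Q(x)\in\Sym_r(\Q)$, and the special cycle $\cZ(T,\mu)\to\cM$ classifies the tuples with $Q(x)=T$. Howard and Madapusi \cite{HM} attach to it a class $\cC(T,\mu)\in\CH^r(\cM)$, and prove that
$$
\phi_\mu(\tau)=\sum_T \cC(T,\mu)\, e(\tr T\tau),\qquad e(t)=e^{2\pi i t},
$$
is a holomorphic Siegel modular form of genus $r$ and weight $r$. To an irreducible component $Y$ of the reduced supersingular locus of $\cM_{\F_p}$, with geometric generic point $\eta$, we attach the theta series
$$
\theta_{Y,\mu}(\tau)=\sum_T R_Y(T,\mu)\,e(\tr T\tau),\qquad
R_Y(T,\mu)=\big|\{x\in V_\mu(\cA_\eta): Q(x)=pT\}\big| .
$$

\begin{BigThm}\label{A}
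For every $\mu$, with $T(p)$ normalized as in Section \ref{ss:hecke},
$$
\phi_\mu\,|\,T(p)=\sum_Y \theta_{Y,\mu}\cdot [Y].
$$
\end{BigThm}

\begin{BigThm}\label{B}
Both sides of this identity are zero. That is, for all $T$ and $\mu$,
$$
\sum_Y R_Y(T,\mu)\,[Y]=0\quad\text{in }\CH^r(\cM).
$$
\end{BigThm}

To see how much Theorem \ref{B} says we decompose it under the Hecke algebra. Let $(V',Q')$ be a positive definite space of dimension $2r$ and discriminant character $\chi$, with a lattice $L'$ that is self-dual away from $N$, and set
$$
X=\SO(V')(\Q)\backslash \SO(V')(\A_f)/\prod_{q\nmid N}\SO(L'_q).
$$
For $q\nmid N$ the Hecke algebra $\T_q$ of the pair $(\OO(V'_q),\OO(L'_q))$, which is generated by Kneser's neighbor operators, acts on locally constant functions $f:X\to\C$. An \emph{eigenform} is a common eigenvector of these algebras. It has Satake parameters $s_q\in \OO_{2r}(\C)$ of determinant $\chi(q)$, and a standard $L$-function
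$$
L^N(s,f)=\prod_{q\nmid N}\det(1-s_qq^{-s})^{-1},
$$
which is meromorphic by the doubling method. If we take $V'=V(\cA_\eta)_\Q$ and $Q'=Q/p$, then each component $Y$ determines a point $y(Y)\in X/K_N$; see Section \ref{ss:locus}. For a function $f$ on $X/K_N$ put
$$
Y(f)=\sum_Y f(y(Y))\cdot Y .
$$

\begin{BigThm}\label{C}
Let $f$ be an eigenform on $X/K_N$ such that $L^N(s,f)$ does not vanish at $s=1$. Assume that
\begin{itemize}
\item[$(*)$] for some prime $q_0\mid N$, no irreducible constituent of the representation of $\SO(V'_{q_0})$ generated by $f$ is isomorphic to its conjugate by a reflection.
\end{itemize}
Then $Y(f)=0$ in $\CH^r(\cM)\otimes\C$. Equivalently, $Y(f)$ is the boundary of a class in $\CH^r(\cM[1/p],1)\otimes\C$.
\end{BigThm}

The hypothesis on the $L$-function holds whenever $f$ transfers to a cuspidal representation of $\GL_{2r}$ \cite{JS}. Condition $(*)$ can be arranged, without disturbing that hypothesis, by adjoining to $N$ one prime $q_0$ such that none of $1,-1,q_0$ is an eigenvalue of $s_{q_0}$.

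The higher Chow cycles of Theorem \ref{C} can be used as in Flach's work. Fix a prime $\ell$ and an isomorphism $\C\cong\Qb_\ell$. Let $S$ be the set of primes dividing $N\ell$, and let $G_S$ be the Galois group of the maximal extension of $\Q$ unramified outside $S$ and $\infty$.

\begin{BigThm}\label{D}
Let $V'$ be any positive definite space of dimension $2r\ge 4$ as above, and let $f$ be an eigenform on $X$ such that $L^N(s,f)$ does not vanish at $s=1$. Let $\rho:G_S\to \OO_{2r}(\Qb_\ell)$ be a continuous representation with Zariski dense image, such that $\rho(\Frob_q)$ and $s_q$ have the same characteristic polynomial for all $q\notin S$. Then
\begin{enumerate}
\item the map $H^1(G_S,\rho)\to\bigoplus_{q\in S}H^1(\Q_q,\rho)$ is injective;
\item the Bloch--Kato Selmer group satisfies
$$
\dim H^1_f(\Q,\rho)\le \dim D_{\mathrm{cris}}(\rho)^{\varphi=1}+\sum_{q\mid N,\ q\ne\ell}\dim H^0(\Q_q,\rho).
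$$
\end{enumerate}
In particular $H^1_f(\Q,\rho)=0$ if no Euler factor of $\rho$ at a prime of $S$ has a pole at $s=0$.
\end{BigThm}

The vanishing of $H^1_f(\Q,\rho)$ is what the Bloch--Kato conjecture \cite{BK} predicts from the nonvanishing of the $L$-function at $s=1$, and (1) is the statement predicted by Jannsen \cite{Ja}. We take $\rho$ as given; see \cite{KS} for Galois representations attached to even orthogonal groups. When $r=2$ it is an Asai representation, for which an Euler system was constructed in \cite{LLZ}. For general $r$ we know of no earlier result of this kind. Two limitations should be stated. We say nothing about the combinations of components that genus $r$ theta series do not detect. We also do not control the boundaries of our cycles at the primes of $S$, and this is the reason for the local terms in (2).

The proof of Theorem \ref{B} runs as follows. It is classical, as a case of the Eichler commutation relation \cite{An}, that $T(p)$ annihilates the genus $r$ theta series of a lattice of rank $2r$ when $\chi(p)=-1$. Indeed, the coefficients of $\theta|T(p)$ count tuples that span an isotropic subspace of dimension $r$ modulo $p$, and there is no such subspace. Applied to $\phi_\mu$, the same count cancels everything outside characteristic $p$. In \cite{HY}, multiplying a homomorphism by a prime inert in both CM fields increases the length of its deformation ring by exactly one. Similarly, what remains here is the supersingular locus with multiplicity one. This is Theorem \ref{A}. Its right hand side is a sum of classical theta series, so
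$$
\phi_\mu|T(p)^2=0.
$$
An argument with the Petersson product then shows that $\phi_\mu|T(p)$ is already zero.

The main external inputs are the modularity theorem of \cite{HM}, the description of the supersingular locus by Howard and Pappas \cite{HP}, and the nonvanishing criterion for theta lifts of Gan, Qiu, and Takeda \cite{GQT}. Vertical parts of special cycles also play a central role in the work of Li and Zhang \cite{LZ}, where they are studied through their intersection numbers.

\section{Special cycles and the supersingular locus}

In this section we prove the geometric identity behind Theorem \ref{A}, and compute the self-intersection of $Y(f)$.

\subsection{Special cycles}\label{ss:special}

We refer to \cite[Section 2]{HM} and \cite{MP} for the following facts. The lattice $V(\cA_S)$ of special endomorphisms is positive definite and saturated in $\End(\cA_S)$. The morphism $\cZ(T,\mu)\to\cM$ is finite and unramified, and \'etale locally it is cut out by $r$ equations. If $T>0$, its generic fiber is empty or has dimension $2m-r=m-1$. At a geometric point $\eta$ of characteristic different from $p$, the $p$-adic realization embeds $V(\cA_\eta)\otimes\Z_p$ isometrically as a direct summand of a lattice isomorphic to $L_p$.

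\begin{Thm}[{\cite[Theorems C and F]{HM}}]\label{HM}
There are classes $\cC(T,\mu)\in\CH^r(\cM)$ with the following properties.
\begin{enumerate}
\item If $\cZ(T,\mu)$ is empty then $\cC(T,\mu)=0$. If $T>0$ and $\cZ(T,\mu)$ has pure codimension $r$, then $\cC(T,\mu)$ is the class of the associated cycle $[\cZ(T,\mu)]$.
\item For any $\Q$-linear $\lambda:\CH^r(\cM)\to\C$, the series $\lambda(\phi_\mu)$ are the components of a holomorphic Siegel modular form of weight $r$ for the Weil representation of $\Sp_{2r}(\Z)$ attached to $(L^\vee/L,Q)$.
\end{enumerate}
\end{Thm}

In \cite{HM} the level is the largest $K$ allowed above. We pull their classes back along a finite \'etale map.

Let $q\nmid N$ be a prime and $U\subset\F_q^r$ a subspace of dimension $j$. Choose $A_U\in M_r(\Z)$ of determinant $q^j$ with $A_U^{-1}\Z^r=\Z^r+q^{-1}U$. Writing $T[B]={}^tBTB$, put
$$
(T,\mu)_U=\big(T[A_U^{-1}],\ \mu A_U^{-1}\big).
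$$
This makes sense because $q$ is invertible on $L^\vee/L$. For a tuple $x$ in a lattice, let $\ker_q(x)\subset\F_q^r$ be the space of linear relations among its entries modulo $q$. The map $x'\mapsto x'A_U$ defines a morphism
\begin{equation}\label{immersion}
\cZ((T,\mu)_U)\longrightarrow\cZ(T,\mu)
\end{equation}
onto the locus where $U\subset\ker_q(x)$. An endomorphism is divisible by $q$ exactly when it kills $\cA[q]$. Hence (\ref{immersion}) is a closed immersion, and is also open after inverting $q$. We will use the M\"obius function $\mathbf m(U)=(-1)^jp^{j(j-1)/2}$ of a subspace $U\subset\F_p^r$ of dimension $j$. It satisfies
\begin{equation}\label{mobius}
\sum_{U\subset U_0}\mathbf m(U)=0\qquad\text{if }U_0\neq0.
\end{equation}

\subsection{Deformation theory}

Let $q\nmid N$, let $k=\overline\F_q$, and let $W=W(k)$. A point $z\in\cM(k)$ has a crystalline realization $H=H_z$. This is a self-dual quadratic $W$-lattice of rank $2r$, with a Frobenius-semilinear isometry $\Phi$ of $H[1/q]$ and an isotropic Hodge line $\omega_z\subset H/qH$. If $\tilde e\in H$ is an isotropic lift of a generator of $\omega_z$, and $H'=\{v\in H:[v,\tilde e]\in qW\}$, then
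\begin{equation}\label{strong}
\Phi^{-1}(H)=H'+Wq^{-1}\tilde e .
\end{equation}
The lattice $V(\cA_z)\otimes\Z_q$ is a direct summand of $H^{\Phi=1}$, and $z$ is supersingular if and only if all slopes of $\Phi$ are zero. Lifts of $z$ to a square-zero thickening $R$ of $k$ correspond to isotropic lines in $H\otimes_WR$ lifting $\omega_z$. A special endomorphism lifts if and only if it is orthogonal to that line. For all of this see \cite[Section 4 and Proposition 5.16]{MP} and \cite[Sections 4--7]{HP}. In particular the tangent bundle of $\cM_k$ is $\Hom(\omega,\omega^\perp/\omega)$, where $\omega$ is the Hodge line in the de Rham realization.

\begin{Lem}\label{regular}
Let $(z,x)\in\cZ(T,\mu)(k)$. If $x_1,\dots,x_r$ are $k$-linearly independent in $H/qH$, then $\cZ(T,\mu)$ is regular of dimension $m$ at $(z,x)$.
\end{Lem}

\begin{proof}
Let $\mathfrak m$ be the maximal ideal of $\cM_W$ at $z$. The first order neighborhood of $z$ is that of the point $\omega_z$ on the quadric in $\mathbb P(H)$. If $\mathbf e$ generates the tautological line there, the equation for lifting $x_i$ is $[x_i,\mathbf e]\in\mathfrak m/\mathfrak m^2$. The map
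$$
H'\to\mathfrak m/\mathfrak m^2,\qquad v\mapsto[v,\mathbf e],
$$
is surjective and kills $qH'+W\tilde e=q\Phi^{-1}(H)$. The target has dimension $2r-1$, so this is the whole kernel. As $\Phi$ fixes each $x_i$, the hypothesis implies that the $x_i$ are independent in $\Phi^{-1}(H)/q\Phi^{-1}(H)$. The $r$ equations are therefore part of a regular system of parameters in a ring of dimension $2m+1$.
\end{proof}

\begin{Lem}\label{dimension}
Let $T>0$. The non-supersingular locus of $\cZ(T,\mu)_k$ has dimension at most $m-1$. The scheme $\cZ(T,\mu)$ is empty or of pure dimension $m$.
\end{Lem}

\begin{proof}
For the first claim we use induction on the $q$-adic valuation of $\det T$, noting that $\cZ(T,\mu)$ is empty unless $T$ is $q$-integral. By (\ref{immersion}) we need only consider a non-supersingular point $(z,x)$ with $\ker_q(x)=0$. The Hodge slopes of $H$ are $-1,0,\dots,0,1$, so the Newton--Hodge decomposition \cite[Theorem 1.6.1]{Ka} shows that $H_0=H^{\Phi=1}\otimes W$ is a self-dual direct summand of $H$. It lies in $H\cap\Phi^{-1}(H)=H'$. Thus $H_0/qH_0$ is a nondegenerate subspace of $\omega_z^\perp$, and it injects into $\omega_z^\perp/\omega_z$. The $x_i$ are independent in $H_0/qH_0$, so the tangent space of $\cZ(T,\mu)_k$ at $(z,x)$ has dimension $2m-r=m-1$.

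The supersingular locus has dimension at most $m$ in every characteristic $q\nmid N$ \cite[Theorem E]{HP}. Hence all components of $\cZ(T,\mu)$ have dimension at most $m$. The local equations give the opposite inequality.
\end{proof}

\subsection{The supersingular locus}\label{ss:locus}

From now on $k=\overline\F_p$. We recall the results of \cite[Theorems A and D, Sections 5--7]{HP}. The special quasi-endomorphisms at a supersingular point form a positive definite space $V'$ of dimension $2r$. It has the same discriminant as $V$, and is locally isomorphic to $V$ except at $p$ and $\infty$. The completion of $\cM_W$ along the supersingular locus is
\begin{equation}\label{unif}
\GSpin(V')(\Q)\backslash \RZ\times G(\A_f^p)/K^p .
\end{equation}
For $z\in\RZ(k)$ the lattice $H_z$ lies in $V'_p\otimes W[1/p]$, on which $\Phi$ acts through the second factor. At the point $[z,g]$, the set $V_{\mu_i}(\cA)$ consists of the $x\in V'$ that lie in $H_z$ and in $g(\mu_i+L\otimes\widehat\Z^p)$.

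A \emph{vertex lattice} is a lattice $\Lambda\subset V'_p$ with $p\Lambda\subset\Lambda^\vee\subset\Lambda$, duals being taken with respect to $Q$. The form $pQ$ makes $\Lambda/\Lambda^\vee$ a nonsplit quadratic space over $\F_p$, of dimension $2d+2$ with $0\le d\le m$. In each connected component of $\RZ$, let $Y_\Lambda$ be the reduced locus on which $\Lambda^\vee$ acts by endomorphisms. Its points are those $z$ with $\Lambda^\vee\subset H_z$, and for general $z\in Y_\Lambda$ we have $H_z\cap V'_p=\Lambda^\vee$. The map
$$
z\mapsto \cL_z=\Phi^{-1}(H_z)/\Lambda^\vee_W
$$
is an isomorphism from $Y_\Lambda$ onto a connected component of the variety of Lagrangian subspaces $\cL\subset(\Lambda/\Lambda^\vee)\otimes k$ with $\dim(\cL\cap\Phi\cL)=d$. This variety is smooth and projective of dimension $d$. As a set, $Y_{\Lambda_1}\cap Y_{\Lambda_2}$ is $Y_{\Lambda_1\cap\Lambda_2}$ if $\Lambda_1\cap\Lambda_2$ is a vertex lattice, and is empty otherwise. The irreducible components are the $Y_\Lambda$ with $d=m$, that is, those for which $\Lambda^\vee$ is self-dual for $Q'=Q/p$.

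It follows that $\theta_{Y,\mu}$ is the genus $r$ theta series of a coset of a positive definite lattice $(V(\cA_\eta),Q')$. This lattice has rank $2r$ and character $\chi$, is self-dual at $p$, and has discriminant form $(L^\vee/L,p^{-1}Q)$, independent of $Y$.

Fix one lattice $L'_p\subset V'_p$ that is self-dual for $Q'$, and put $L'_q=L_q$ for $q\ne p$. To the image of $Y_\Lambda\times\{g\}$ in (\ref{unif}), where $\Lambda^\vee=h_pL'_p$ with $h_p\in\SO(V'_p)$, we attach the class of $(h_p,g)$ in $X/K_N$. This defines a surjection $y$ from the set of geometric components onto $X/K_N$, compatible with Hecke correspondences away from $Np$. The class is determined by the quadratic lattice $V(\cA_\eta)$ together with its prime-to-$p$ level structure. It is therefore constant on Galois orbits, and $y(Y)$ is defined for components over $\F_p$.

\begin{Lem}\label{transverse}
Suppose $d=m$, and let $z\in Y_\Lambda(k)$ satisfy $H_z\cap V'_p=\Lambda^\vee$. If $x_1,\dots,x_r\in\Lambda^\vee$ are $\F_p$-linearly independent in $\Lambda^\vee/p\Lambda^\vee$, then they are $k$-linearly independent in $H_z/pH_z$.
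\end{Lem}

\begin{proof}
We use the basis introduced by Ogus \cite{Og}. Put $\Omega=\Lambda^\vee\otimes k$, and identify it with $(\Lambda/\Lambda^\vee)\otimes k$ by division by $p$. The kernel of $\Omega\to H_z/pH_z$ is the Lagrangian $\cL'=\Phi\cL_z$. By the hypothesis on $z$ it contains no nonzero $\F_p$-rational vector, and hence no nonzero $\Phi$-stable subspace.

Since $\cL'\cap\Phi^{-1}\cL'$ is a hyperplane in $\cL'$, there is a nonzero vector $v$ in $\bigcap_{i=0}^{r-1}\Phi^{-i}\cL'$. The vectors $v,\Phi v,\dots,\Phi^{r-1}v$ form a basis of $\cL'$, as otherwise their span would be $\Phi$-stable. The orthogonal complement of the span of all the $\Phi^iv$ is then a $\Phi$-stable subspace of $\cL'$, so it is zero. Thus the $\Phi^iv$ span $\Omega$. The operator $\Phi$ acts on the $r$-dimensional space $\Omega/\sum kx_i$, which is consequently spanned by the first $r$ of them. Hence $\cL'\cap\sum kx_i=0$.
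\end{proof}

\subsection{The primitive part of a special cycle}

\begin{Prop}\label{primitive}
If $T>0$ lies in $\GL_r(\Z_{(p)})$, then
$$
\sum_{U\subset\F_p^r}\mathbf m(U)\,\cC((pT,\mu)_U)=\sum_YR_Y(T,\mu)\,[Y].
$$
\end{Prop}

\begin{proof}
Write $\cZ=\cZ(pT,\mu)$ and $\cZ_U=\cZ((pT,\mu)_U)\subset\cZ$. By Lemma \ref{dimension} and Theorem \ref{HM}, the left hand side is the image of the $m$-dimensional cycle $\sum\mathbf m(U)[\cZ_U]$ on $\cZ$. We compute its multiplicity at each geometric generic point $(\eta,x)$ of $\cZ$.

Suppose that $\eta$ has characteristic different from $p$. As $Q(x)\equiv0\pmod p$, the tuple $x$ spans a totally isotropic subspace of $V(\cA_\eta)\otimes\F_p\subset L/pL$. Because $\chi(p)=-1$, such a subspace has dimension less than $r$. Thus $\ker_p(x)\neq0$. Near our point, $\cZ_U$ is equal to $\cZ$ if $U\subset\ker_p(x)$, and is empty otherwise. The multiplicity is zero by (\ref{mobius}).

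Suppose that $\eta$ has characteristic $p$. By Lemma \ref{dimension} it is a generic point of a supersingular component $Y$. Conversely, above a geometric generic point of any $Y$ there lie exactly $R_Y(T,\mu)$ points of $\cZ$, and each is a generic point. The matrix $Q'(x)=T$ is invertible modulo $p$, so $\ker_p(x)=0$ and only $U=0$ contributes. Lemmas \ref{transverse} and \ref{regular}, applied at a general closed point of the component, show that $\cZ$ is reduced at $(\eta,x)$. The multiplicity is one.
\end{proof}

\subsection{Intersection numbers}

The next proposition is needed only for Theorem \ref{D}. It is a weak form of the calculation of intersection matrices in \cite{XZ}, and we give a direct proof for our group. Let $\OO_{2r}^-$ be the component of $\OO_{2r}$ of determinant $-1$.

\begin{Prop}\label{intersection}
There is a nonzero conjugation invariant regular function $\Delta$ on $\Gm\times\OO^-_{2r}$, depending only on $r$, such that for every eigenform $f$ on $X/K_N$ the self-intersection of $Y(f)$ on $\cM_k$ is
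$$
Y(f)\cdot Y(f)=\Delta(p,s_p)\sum_{\overline Y}f(y(\overline Y))^2 .
$$
The sum is over the geometric components of the supersingular locus.
\end{Prop}

\begin{proof}
Let $Y_1$ and $Y_2$ be irreducible components of $\RZ$ that meet, and let $Z=Y_\Lambda$, of dimension $d$, be their reduced intersection. We first show that their intersection number in the special fiber is $c_d(p)$, for a polynomial $c_d$ depending only on $d$, with $c_0=1$.

Let $\cE$ be the image of $\Lambda^\vee\otimes\mathcal O_Z$ in the de Rham realization. As $pH_z\subset\Lambda^\vee_W\subset H_z$, it is a subbundle of corank $d+1$. Deformation theory gives $T_Z\subset\Hom(\omega,\cE^\perp/\omega)$, and equality holds by comparing ranks. The same applies to $Y_i$, where the corresponding bundle $\cE_i$ is Lagrangian, and we have $\cE=\cE_1+\cE_2$ on $Z$. Thus $T_Z=T_{Y_1}\cap T_{Y_2}$, so $Z$ is the scheme-theoretic intersection. The excess bundle is
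$$
\Hom(\omega,\omega^\perp/\cE)\cong T_Z^\vee\otimes\omega^{-2},
$$
and the intersection number is the degree of its top Chern class. The kernel of $\Lambda^\vee\otimes\mathcal O_Z\to\cE$ is $\Phi\cL$, where $\cL$ is the tautological Lagrangian. Hence $c_1(\cE^\perp)=c_1(\cE)=-p\,c_1(\cL)$, and
\begin{equation}\label{omega}
(d+1)\,c_1(\omega)=-c_1(T_Z)-p\,c_1(\cL).
\end{equation}

Let $\mathbf G^+$ and $\mathbf G^-$ be the two components of the Lagrangian Grassmannian in dimension $2d+2$, with $Z\subset\mathbf G^+$. Let $\mathbf O\subset\mathbf G^+\times\mathbf G^-$ be the smooth variety of pairs $(\cL,\cL')$ for which $\cK=\cL\cap\cL'$ has dimension $d$. Its normal bundle is $\bigwedge^2\cK^\vee$, and $2c_1(\cL/\cK)=c_1(\cL)-c_1(\cL')$. All these varieties are defined over $\Z[1/2]$, and the rational Chow ring of $\mathbf G^\pm$ is generated by tautological Chern classes. So the class of $\mathbf O$, and the Chern classes of its normal bundle, are polynomials in the $c_i(\cL)$ and $c_i(\cL')$ that do not depend on $p$. Now $Z$ is the inverse image of $\mathbf O$ under $(1,\Phi)$. This map is transverse to $\mathbf O$ because $d\Phi=0$, and it pulls $c_i(\cL')$ back to $p^ic_i(\cL)$. Together with (\ref{omega}), this expresses the intersection number as the integral over $\mathbf G^+$ of a fixed polynomial in $p$ and the $c_i(\cL)$. For $d=0$ the scheme $Z$ is a reduced point. This proves the claim.

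Two components $Y_{\Lambda_1}$ and $Y_{\Lambda_2}$ in the same connected component meet in dimension $m-i$ exactly when the self-dual lattices $\Lambda_1^\vee$ and $\Lambda_2^\vee$ satisfy $\Lambda_1^\vee/(\Lambda_1^\vee\cap\Lambda_2^\vee)\cong\F_p^i$. Let $t_i\in\T_p$ be the corresponding neighbor operator. Since $K$ is neat, the quotient map in (\ref{unif}) is a local isomorphism and is birational on each component. Therefore
$$
\overline Y\cdot Y(f)=\sum_{i=0}^mc_{m-i}(p)\,(t_if)(y(\overline Y)).
$$
Write the eigenvalues of $s_p$ as $1,-1,\alpha_1^{\pm1},\dots,\alpha_m^{\pm1}$, and let $\sigma_j$ be the $j$-th elementary symmetric function of the $\alpha_a+\alpha_a^{-1}$. By Macdonald's formula \cite{Ma}, the eigenvalue of $t_i$ is $\sum_{j\le i}b_{ij}(p)\sigma_j$, where the $b_{ij}$ are Laurent polynomials depending only on $r$ and $b_{ii}$ is a nonzero monomial. Take $\Delta=\sum_{i,j}c_{m-i}b_{ij}\sigma_j$. The coefficient of $\sigma_m$ in it is $b_{mm}\neq0$.
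\end{proof}

\section{Siegel modular forms}

In this section we prove Theorems \ref{A}, \ref{B}, and \ref{C}.

\subsection{The Hecke operator}\label{ss:hecke}

For a symplectic similitude $g=\left(\begin{smallmatrix}A&B\\C&D\end{smallmatrix}\right)$ with positive multiplier put $(F|g)(\tau)=\det(C\tau+D)^{-r}F(g\tau)$. Fix a multiple $N_1$ of $4$, with the same prime factors as $N$, such that $\Gamma=\Gamma(N_1)\subset\Sp_{2r}(\Z)$ acts trivially in the Weil representations attached to $(L^\vee/L,Q)$ and $(L^\vee/L,p^{-1}Q)$. Let $\alpha=\mathrm{diag}(1_r,p1_r)$, and define
$$
F|T(p)=p^{r(r-1)/2}\sum_{g\in\Gamma\backslash\Gamma\alpha\Gamma}F|g .
$$

\begin{Lem}\label{hecke}
Let $F_\mu=\sum_Ta(T,\mu)e(\tr T\tau)$ be the components of a form of weight $r$ for either of these Weil representations. For $T\in\Sym_r(\Z_{(p)})$, the $T$-th coefficient of $F_\mu|T(p)$ is
$$
\sum_{U\subset\F_p^r}\mathbf m(U)\,a((pT,\mu)_U).
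$$
The other coefficients are zero.
\end{Lem}

\begin{proof}
We use the standard coset representatives \cite{An}. They are
$$
g=\gamma_A\begin{pmatrix}A&BD\\0&D\end{pmatrix},\qquad A=A_U,\quad D=p\,{}^tA^{-1}.
$$
Here $U$ runs over the subspaces of $\F_p^r$, the matrix $\gamma_A\in\Sp_{2r}(\Z)$ is congruent to $\mathrm{diag}(A^{-1},{}^tA)$ modulo $N_1$, and $B$ runs over the rational symmetric matrices with $BD\in N_1M_r(\Z)$, modulo $N_1\Sym_r(\Z)$. Let $j=\dim U$. The formula for the action of the Siegel Levi in the Weil representation gives $F_\mu|\gamma_A=\chi(p)^jF_{\mu A^{-1}}$, so
$$
F_\mu|g=(-1)^jp^{-r(r-j)}\sum_{T'}a(T',\mu A^{-1})\,e(\tr T'B)\,e(p^{-1}\tr T'[A]\tau).
$$
Only $p$-integral $T'$ occur. Putting $A$ in the form $\mathrm{diag}(p1_j,1_{r-j})$, we see that the sum of $e(\tr T'B)$ over $B$ is $p^{(r-j)(r-j+1)/2}$ if $T=p^{-1}T'[A]$ is $p$-integral, and is zero otherwise. Finally,
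$$
\frac{r(r-1)}2-r(r-j)+\frac{(r-j)(r-j+1)}2=\frac{j(j-1)}2 .
$$
\end{proof}

\begin{Lem}\label{thetakilled}
For every $Y$ and $\mu$ we have $\theta_{Y,\mu}|T(p)=0$.
\end{Lem}

\begin{proof}
By Lemma \ref{hecke}, the $T$-th coefficient is the sum over all $x\in V_\mu(\cA_\eta)$ with $Q'(x)=pT$ of $\sum_{U\subset\ker_p(x)}\mathbf m(U)$. The space $(V(\cA_\eta)\otimes\F_p,Q')$ is nondegenerate and nonsplit of dimension $2r$, so $\ker_p(x)\ne0$. Now use (\ref{mobius}).
\end{proof}

\subsection{Unimodular coefficients}

The following lemma spares us the study of special cycles for which $p$ divides $\det T$. It belongs to a familiar circle of results on primitive Fourier coefficients; compare \cite{BD}, where a similar induction is used.

\begin{Lem}\label{unimodular}
Let $F=\sum a(T)e(\tr T\tau)$ be a nonzero holomorphic Siegel modular form of genus $n\geq1$ and integral or half-integral weight $w>(n-1)/2$, for a principal congruence subgroup $\Gamma(N')$ with $4\mid N'$ and $p\nmid N'$. Then $a(T)\ne0$ for some $T\in\GL_n(\Z_{(p)})$.
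\end{Lem}

\begin{proof}
Suppose that $a(T)\neq 0$ only for $T\equiv0\pmod p$. Then $F$ is invariant under translation by $p^{-1}N'\Sym_n(\Z)$. The group generated by these translations and $\Gamma(N')$ is unbounded in $\Sp_{2n}(\Q_p)$, because $\Gamma(N')$ is dense in the maximal compact subgroup $\Sp_{2n}(\Z_p)$. It therefore contains the lattice $\Gamma(N')$ with infinite index, and is not discrete in $\Sp_{2n}(\R)$. The Lie algebra of its closure is nonzero and is normalized by a Zariski dense subgroup, so the group is dense. Hence $|F|^2\det(\mathrm{Im}\,\tau)^w$ is a nonzero constant. This is impossible, since $w>0$ and $\log\det(\mathrm{Im}\,\tau)$ is not pluriharmonic.

So $a(T)\ne0$ for some $T\not\equiv0\pmod p$. As $p$ is odd, after a change of variables in $\mathrm{SL}_n(\Z)$ we may assume that the lower right entry $t$ of $T$ is a $p$-adic unit. If $n=1$ we are done. Otherwise the Fourier--Jacobi coefficient of $F$ of index $t$ is nonzero. The components of its theta decomposition \cite{Zi} are Siegel modular forms of genus $n-1$ and weight $w-1/2$, whose level is prime to $p$ because $2N't$ is a $p$-adic unit. Their nonzero Fourier coefficients are the numbers
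$$
a\begin{pmatrix}T'&b\\{}^tb&t\end{pmatrix},\qquad\text{in degree }T'-t^{-1}b\,{}^tb .
$$
By induction one of these is nonzero with $T'-t^{-1}b\,{}^tb\in\GL_{n-1}(\Z_{(p)})$, and then the displayed matrix lies in $\GL_n(\Z_{(p)})$.
\end{proof}

\subsection{Vanishing of the supersingular theta series}

Fix a $\Q$-linear map $\lambda:\CH^r(\cM)\to\C$, and put
$$
F_\mu=\lambda(\phi_\mu),\qquad \Theta_\mu=\sum_Y\lambda([Y])\,\theta_{Y,\mu}.
$$
It is enough to prove Theorems \ref{A} and \ref{B} after applying every such $\lambda$.

\begin{proof}[Proof of Theorem \ref{A}]
The difference $F_\mu|T(p)-\Theta_\mu$ is a holomorphic form of genus $r$ and weight $r$ for $\Gamma$. By Lemma \ref{hecke} and Proposition \ref{primitive}, its coefficients vanish at all $T\in\GL_r(\Z_{(p)})$. It is zero by Lemma \ref{unimodular}.
\end{proof}

\begin{Lem}\label{cusp}
Each $\Theta_\mu$ is a cusp form.
\end{Lem}

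\begin{proof}
The span of the $\Theta_\mu$ is stable under $\Sp_{2r}(\Z)$, so it suffices to show that the $T$-th coefficient of every $\Theta_\mu$ vanishes when $T$ is singular. After a change of basis we may assume that the last row and column of $T$ are zero. By Theorem \ref{A} and Lemma \ref{hecke}, the coefficient is
\begin{equation}\label{singular}
\sum_U\mathbf m(U)\,\lambda\big(\cC((pT,\mu)_U)\big).
\end{equation}
If $\mu_r\ne0$ then $\cZ(pT,\mu)$ is empty, since $Q(x_r)=0$ forces $x_r=0$. All terms then vanish. Suppose $\mu_r=0$. Modularity implies that $\cC(T[A],\mu A)=\cC(T,\mu)$ for $A\in\GL_r(\Z)$. Thus $\cC((pT,\mu)_U)$ depends only on the isomorphism class of the lattice $\Z^r+p^{-1}U$ with its quadratic form $pT$ and its homomorphism $\mu$ to $L^\vee/L$. The form and the homomorphism both factor through the projection to the first $r-1$ coordinates. So the class depends only on the image $\overline U$ of $U$ in $\F_p^{r-1}$. A given $\overline U$ of dimension $j$ is the image of $p^j$ subspaces of dimension $j$ and of one subspace of dimension $j+1$. Since
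$$
p^j\cdot(-1)^jp^{j(j-1)/2}+(-1)^{j+1}p^{j(j+1)/2}=0,
$$
the sum (\ref{singular}) is zero.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
Let $J=\left(\begin{smallmatrix}0&1_r\\-1_r&0\end{smallmatrix}\right)$. It normalizes $\Gamma$ and satisfies $J\alpha J^{-1}=p\alpha^{-1}$. Hence the adjoint of $T(p)$ for the Petersson product is $J\,T(p)\,J^{-1}$. By Lemma \ref{cusp} we may pair $\Theta_\mu$ with any holomorphic form, and we find
$$
\langle\Theta_\mu,\Theta_\mu\rangle=\langle F_\mu|T(p),\Theta_\mu\rangle=\langle F_\mu,\Theta_\mu|J|T(p)|J^{-1}\rangle .
$$
The form $\Theta_\mu|J$ is a linear combination of the $\theta_{Y,\mu'}$, so it is killed by $T(p)$, by Lemma \ref{thetakilled}. Therefore $\Theta_\mu=0$.
\end{proof}

\subsection{Theta lifts}

Let $\Q_N=\prod_{q\mid N}\Q_q$, and let $\mathbf 1^N$ be the characteristic function of $\prod_{q\nmid N}(L'_q)^r$. For a Schwartz function $\varphi$ on $(V'\otimes\Q_N)^r$ and $T\in\Sym_r(\Q)$, define a function on $X$ by
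\begin{equation}\label{rep}
R_{T,\varphi}(h)=\sum_{x\in (V')^r,\ Q'(x)=T}(\varphi\otimes\mathbf 1^N)(h^{-1}x).
\end{equation}
Let $\cR$ be the span of these functions.

\begin{Lem}\label{span}
If $f\in\cR$ is $K_N$-invariant, then $Y(f)=0$ in $\CH^r(\cM)\otimes\C$.
\end{Lem}

\begin{proof}
If $\varphi$ is the characteristic function of the coset $\mu$, then $R_{T,\varphi}(y(Y))=R_Y(T,\mu)$, and this is Theorem \ref{B}. Any $\varphi$ becomes a linear combination of such functions after replacing $L$ by $N^aL$ with $a$ large, and shrinking $K_N$ accordingly. Pullback along the resulting finite \'etale cover of $\cM$ is injective on Chow groups, and takes $Y(f)$ to the cycle $Y(f)$ of the smaller level.
\end{proof}

Write $\OO=\OO(V')$. We need three facts about the theta correspondence between $\OO$ and the groups $\Sp_{2j}$. For an irreducible representation $\pi_q$ of $\OO(\Q_q)$, let $n(\pi_q)$ be the least $j$ for which its lift to $\Sp_{2j}$ is nonzero. The lift is then nonzero for all larger $j$.

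\begin{itemize}
\item[(a)] We have $n(\pi_q)+n(\pi_q\otimes\det)=2r$ \cite{SZ}.
\item[(b)] For $q\nmid N$, the $\OO(L'_q)$-invariant Schwartz functions on $(V'_q)^r$ are generated under $\Sp_{2r}(\Q_q)$ by the characteristic function of $(L'_q)^r$ \cite[Chapitre 5]{MVW}. Likewise, by classical invariant theory, the Gaussian generates the $\OO(\R)$-invariants in the Fock model.
\item[(c)] Let $\pi$ be an irreducible automorphic representation of $\OO(\A)$ whose global lifts to $\Sp_{2j}$ vanish for $j<r$. If all its local lifts to $\Sp_{2r}$ are nonzero, and its complete standard $L$-function does not vanish at $s=1$, then its global lift to $\Sp_{2r}$ is nonzero \cite[Theorems 1.3 and 1.4]{GQT}.
\end{itemize}

\begin{proof}[Proof of Theorem \ref{C}]
By Lemma \ref{span} it is enough to show that $f\in\cR$. The set $X$ is the open and closed subset of
$$
\widetilde X=\OO(\Q)\backslash\OO(\A_f)/\prod_{q\nmid N}\OO(L'_q)
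$$
on which the signs $\det h_q$, for $q\mid N$, are all equal. Let $\widetilde\cR$ be the span of the functions (\ref{rep}) on $\widetilde X$. By (b) and strong approximation for $\Sp_{2r}$, a function on $\widetilde X$ orthogonal to $\widetilde\cR$ has zero theta lift to $\Sp_{2r}$ for every choice of Schwartz function. The automorphic forms with this last property form a subrepresentation $\mathcal N$. If an irreducible automorphic representation $\pi$ is not isomorphic to a constituent of $\mathcal N$, then it is orthogonal to $\mathcal N$. By admissibility, every function on $\widetilde X$ that lies in such a $\pi$ belongs to $\widetilde\cR$.

Extend $f$ by zero to $\widetilde X$. It remains an eigenform, and is a finite sum of functions $f_i$ on $\widetilde X$ lying in irreducible automorphic representations $\pi_i$. Each $\pi_i$ is trivial at infinity, and is unramified with parameter $s_q$ at $q\nmid N$. By $(*)$, the component $\pi_{i,q_0}$ is induced from $\SO(V'_{q_0})$. It is thus isomorphic to its twist by $\det$, and (a) gives $n(\pi_{i,q_0})=r$. By (a) again, there is a set $\Sigma_i$ of primes dividing $N$ such that
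$$
\pi_i'=\pi_i\otimes\sgn_{\Sigma_i},\qquad \sgn_{\Sigma_i}(h)=\prod_{q\in\Sigma_i}\det h_q,
$$
satisfies $n(\pi'_{i,q})\le r$ for all $q\mid N$. Adding or removing $q_0$, we may take $|\Sigma_i|$ even. Then $\pi_i'$ is automorphic, and $\sgn_{\Sigma_i}=1$ on $X$.

We check the hypotheses of (c) for $\pi_i'$. The lifts to smaller groups vanish because of $q_0$. The local lift at infinity is nonzero. Let $q\nmid N$, and let $x\in(V'_q)^{r-1}$. The orthogonal complement of $x$ in $L'_q$ has rank at least $r+1$, so it contains a vector of unit norm, and $x$ is fixed by a reflection in $\OO(L'_q)$. The character $\det$ of $\OO(L'_q)$ therefore does not occur in the Schwartz space of $(V'_q)^{r-1}$. Hence $n(\pi'_{i,q}\otimes\det)\ge r$, and $n(\pi'_{i,q})\le r$ by (a). Finally, local $L$-factors have no zeros, so the complete $L$-function does not vanish at $s=1$.

These conditions depend only on the isomorphism class of $\pi_i'$, so $\pi_i'$ does not occur in $\mathcal N$. Thus $f_i\cdot\sgn_{\Sigma_i}\in\widetilde\cR$. Summing over $i$ and restricting to $X$ gives $f\in\cR$. The last assertion of the theorem follows from the localization sequence
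$$
\CH^r(\cM[1/p],1)\longrightarrow\CH^m(\cM_{\F_p})\longrightarrow\CH^r(\cM).
$$
\end{proof}

\section{Selmer groups}

In this section $V'$, $f$, and $\rho$ are as in Theorem \ref{D}, and $E=\Qb_\ell^{2r}$ is the space of $\rho$. The neighbor operators are real and self-adjoint, so we may assume that $f$ is real valued. Let $\epsilon$ be the cyclotomic character. The image of $(\epsilon,\rho)$ is Zariski dense in $\Gm\times\OO_{2r}$, as these two groups have no nontrivial common quotient. By Chebotarev's theorem we can choose distinct primes $q_0,q_1,q_2\notin S$ such that none of $1,-1,q_i$ is an eigenvalue of $s_{q_i}$.

\subsection{The congruence relation}

The following lemma is a case of Nekov\'a\v r's semisimplicity criterion \cite{Ne}, adapted to a disconnected group.

\begin{Lem}\label{semisimple}
Let $\rho'$ be a finite dimensional continuous representation of $\mathrm{Gal}(\Qb/\Q)$. If $\rho'(g)$ is annihilated by the characteristic polynomial of $\rho(g)$ for every $g$, then $\rho'$ is a direct sum of copies of $\rho$.
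\end{Lem}

\begin{proof}
The relation persists on the Zariski closure of the image of $\rho\oplus\rho'$. The kernel $\mathbf U$ of the map from this group onto $\OO_{2r}$ is therefore unipotent, and the group is $\mathbf U\rtimes\OO_{2r}$. Every weight of $\SO_{2r}$ on $\rho'$ is a weight of $E$, so the restriction of $\rho'$ to $\OO_{2r}$ is a sum of copies of $E$ and $E\otimes\det$. The latter cannot occur: since $r\ge2$, a general element of $\OO_{2r}^-$ has an eigenvalue whose negative is not an eigenvalue.

The Lie algebra of $\mathbf U$ now lies in a sum of copies of $\End(E)$, and every irreducible $\SO_{2r}$-constituent of $\End(E)$ has a nonzero vector of weight zero. If $\mathbf U\ne1$, some $u\ne1$ in $\mathbf U$ thus commutes with a maximal torus. For $t$ in this torus with distinct eigenvalues on $E$, the operator $\rho'(tu)$ is killed by a separable polynomial but is not semisimple. Hence $\mathbf U=1$.
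\end{proof}

We also recall the congruence relation for a Shimura variety $M$ as in the introduction \cite{Li,Wu}. At a good prime $q\neq\ell$, let $\widetilde\T_q$ be the part of the spherical Hecke algebra of $G(\Q_q)$ that is invariant under conjugation by $\OO(L_q)$. It maps onto $\T_q$. The relation says that the geometric Frobenius at $q$, acting on the $\ell$-adic cohomology of $M_{\Qb}$ with or without compact supports, is a root of the Hecke polynomial $h_q(x)\in\widetilde\T_q[x]$. The character of $\T_q$ with Satake parameter $s_q$ sends $h_q(x)$ to $\det(x-q^ms_q)$.

\subsection{Construction of cohomology classes}

\begin{Prop}\label{classes}
Suppose that $p\nmid N\ell q_0q_1q_2$ satisfies $\chi(p)=-1$ and $\Delta(p,s_p)\ne0$. Then $\rho$ is de Rham at $\ell$, and there is a class $\kappa_p\in H^1(\Q,\rho(1))$ that is
\begin{enumerate}
\item unramified outside $S\cup\{q_0,p\}$;
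\item ramified at $p$;
\item in $H^1_g(\Q_\ell,\rho(1))$ at $\ell$.
\end{enumerate}
\end{Prop}

\begin{proof}
Since $\chi(p)=-1$, the spaces $(V'_p,Q')$ and $(V'_p,pQ')$ have opposite Hasse invariants. So there is a space $V$ of signature $(2m,2)$ that is isomorphic to $(V',pQ')$ at all primes $q\ne p$, and to $(V',Q')$ at $p$. Choose a lattice $L\subset V$ that is self-dual away from $N$. We apply the results above with $Nq_0$ in place of $N$, and write $\cM$ for the model over $\Z[1/Nq_0]$. The definite space of Section \ref{ss:locus} is then isometric to $(V',Q')$. After translating $f$ to match the self-dual lattices, and taking $K$ small, we may view $f$ as a function of the supersingular components. A semisimple class in $\OO_{2r}(\C)$ with no eigenvalue $\pm1$ splits into two $\SO_{2r}(\C)$-classes, which the outer automorphism interchanges. Thus $(*)$ holds at $q_0$, and Theorem \ref{C} provides
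$$
\xi\in\CH^r(\cM[1/p],1)\otimes\Qb_\ell\qquad\text{with boundary }Y(f).
$$

Write $\mathrm H^i=H^i(M_{\Qb},\Qb_\ell)$, and $\mathrm H^i_c$ for cohomology with compact supports. At each good prime other than $\ell$ these groups agree with those of the geometric special fiber, because there is a smooth compactification whose boundary is a relative normal crossings divisor \cite{MP2}. The cycle $Y(f)$ is proper, and so has a class in $\mathrm H_c^{2m}(m)$. This class lies in the subspace on which all $\widetilde\T_q$, for $q\nmid Nq_0p\ell$, act by their eigenvalues on $f$. By the congruence relation, Chebotarev's theorem, and Lemma \ref{semisimple}, that subspace is a direct sum of copies of $\rho$. Proposition \ref{intersection} gives $Y(f)\cdot Y(f)\neq0$, so one of these copies pairs nontrivially with $\cl(Y(f))\in \mathrm H^{2m}(m)$. Poincar\'e duality and the self-duality of $\rho$ now yield a Galois equivariant map
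$$
\pr:\mathrm H^{2m}(m)\longrightarrow\rho,\qquad\pr(\cl(Y(f)))\neq0,
$$
on which the Hecke operators act by their eigenvalues on $f$.

For $i=1,2$, the operator $h_{q_i}(q_i^r)$ kills the Galois invariants of $\mathrm H^{2m+1}(r)$. Its eigenvalue on $f$ is $\det(q_i^r-q_i^ms_{q_i})$, which is nonzero. Let $\mathbf t_i$ be its multiple with eigenvalue $1$. The \'etale realization of $\mathbf t_i\xi$ lies in $H^{2m+1}(M,\Qb_\ell(r))$ and maps to zero in $\mathrm H^{2m+1}(r)$. By the Hochschild--Serre spectral sequence it determines a class in $H^1(\Q,\mathrm H^{2m}(r))$. Define $\kappa_p$ to be the image of this class under $\pr$. It does not depend on $i$, since both choices agree with the class obtained from $\mathbf t_1\mathbf t_2\xi$.

Given $q\notin S\cup\{q_0,p\}$, choose $i$ with $q_i\ne q$. The realization of $\mathbf t_i\xi$ extends to $\cM_{\Z_q}$, so $\kappa_p$ is unramified at $q$. The \'etale realization is compatible with localization sequences \cite{CD}. Hence, if $I_p$ is the inertia group, the image of $\kappa_p$ in $H^1(I_p,\rho(1))=E$ is
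$$
\pm\,\pr(\mathbf t_i\,\cl(Y(f)))=\pm\,\pr(\cl(Y(f)))\neq0 .
$$
Finally, $\rho$ is de Rham as a quotient of $\mathrm H^{2m}(m)$. For any variety over $\Q_\ell$, the \'etale regulator factors through syntomic cohomology, and the resulting classes in Galois cohomology lie in $H^1_g$ \cite[Theorems A and B]{NN}. This gives (3).
\end{proof}

\subsection{Proof of Theorem \ref{D}}

The rest of the argument is Flach's \cite{Fl}. Let $\gamma\in H^1(G_S,\rho)$ be a class that is trivial at every $q\in S\smallsetminus\{\ell\}$ and lies in $H^1_e(\Q_\ell,\rho)$ at $\ell$. We claim that $\gamma=0$. This gives (1) at once. It also gives (2), because $H^1_f(\Q_q,\rho)$ has the same dimension as $H^0(\Q_q,\rho)$ for $q\ne\ell$, while $H^1_f(\Q_\ell,\rho)/H^1_e(\Q_\ell,\rho)$ has the same dimension as $D_{\mathrm{cris}}(\rho)^{\varphi=1}$ \cite[Section 3]{BK}.

Suppose that $\gamma\ne0$, and represent it by a cocycle. Consider the Zariski closure of the image of $(\gamma,\rho):G_S\to E\rtimes\OO_{2r}$. It meets $E$ in an $\OO_{2r}$-submodule. If this submodule were zero, $\gamma$ would come from an algebraic cocycle of the reductive group $\OO_{2r}$, and would be a coboundary. So the closure is everything, and it follows as before that
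$$
(\epsilon,\gamma,\rho):G_S\longrightarrow\Gm\times(E\rtimes\OO_{2r})
$$
has Zariski dense image. The conditions
$$
\det s=-1,\qquad \Delta(t,s)\neq0,\qquad\dim E^{s=1}=1,\qquad v\notin(s-1)E
$$
define a nonempty, open, conjugation invariant set of triples $(t,v,s)$. By Chebotarev's theorem this set contains the image of an arithmetic Frobenius $\Frob_p$ for some $p\nmid N\ell q_0q_1q_2$.

Let $\kappa_p$ be the class of Proposition \ref{classes}. Global reciprocity for the local Tate pairings gives
$$
\sum_q\langle\gamma,\kappa_p\rangle_q=0 .
$$
The terms with $q\notin S\cup\{q_0,p\}$ vanish because both classes are unramified. Those with $q\in S\smallsetminus\{\ell\}$ vanish by assumption. The term at $q_0$ vanishes because $H^1_{\mathrm{ur}}(\Q_{q_0},\rho)=E/(\rho(\Frob_{q_0})-1)E$ is zero. The term at $\ell$ vanishes because $H^1_e$ and $H^1_g$ annihilate each other \cite[Proposition 3.8]{BK}. At $p$, putting $s=\rho(\Frob_p)$, the pairing of unramified classes with residues is the perfect pairing between the lines $E/(s-1)E$ and $E^{s=1}$. The class $\gamma$ is nonzero in the first by the choice of $p$, and $\kappa_p$ is nonzero in the second because it is ramified. Thus $\langle\gamma,\kappa_p\rangle_p\ne0$, a contradiction. \qed

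\end{document}
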